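# Absence of first order transitions in the ground state of monolayer and bilayer graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the half-filled Hubbard model on a connected periodic bipartite lattice, for instance Bernal bilayer graphene with hoppings $\gamma_0,\gamma_1,\gamma_3$. For every $U>0$ we prove that the ground state has a thermodynamic limit, equal to the uniform average of the spin rotations of a single state. The correlation functions are continuous, and the specific energy is continuously differentiable, in $U$ and in the hoppings. Thus there is no first order transition, and no nematic or Kekulé bond order, at any coupling. On the honeycomb lattice we also prove that the Néel magnetization is continuous in $U$, so that antiferromagnetism can only set in continuously. The proof uses no small parameter. It combines reflection positivity with a Lee-Yang theorem, applied to perturbations that oscillate in imaginary time.

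## 1. Introduction

At weak coupling, half-filled graphene is well understood. Giuliani and Mastropietro [GM10] constructed the ground state of the Hubbard model on the honeycomb lattice. Giuliani and Jauslin [GJ15] did the same for spinless fermions on the Bernal bilayer. In both cases the system is a semimetal, analytic in the coupling $U$.

The question behind much of the physics literature is what happens when $U$ grows. For the bilayer, renormalization group computations give a competition between nematic, antiferromagnetic and other phases [Va10, CTV12], and simulations of the Hubbard model find a transition to an antiferromagnet [PLMK16]. For the monolayer, such a transition was observed in [ST92], and later simulations indicate that it is continuous [SOY12, AH13]. Continuity is not a general feature of Mott transitions: in dynamical mean field theory, metal and insulator coexist [GKKR96]. These transitions lie outside the domain of convergent expansions.

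For Ising ferromagnets, continuity of the transition and the structure of the pure phases are known [ADS15, Bo06, Ra20]. The proofs use monotonicity and graphical representations that have no known fermionic counterpart. For the Hubbard model at arbitrary $U$, the closest results are Lieb's theorems in finite volume [Li89], the susceptibility bounds of Kubo and Kishi [KK90], and the inequality of Koma and Tasaki [KT93] between long range order and spontaneous magnetization. Recently, Rayudu, Misawa, Zhao and Takahashi [RMZT26] proved a Lee-Yang theorem for fermions, which concerns the dependence on a non-zero staggered field.

In the present work we control the dependence on $U$ and on the hoppings at zero field and zero temperature, whether or not there is magnetic order.

### 1.1. Definition of the model

The sites are $x=(a,\alpha)\in\mathbb Z^d\times\mathcal A$, with $\mathcal A$ finite, and we identify $\alpha$ with $(0,\alpha)$. Each site has a sign $\eta_x=\pm1$ that depends only on $\alpha$. The Hamiltonian is

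$$H=-\sum_{x,y,\sigma}\gamma_{xy}c^\dagger_{x\sigma}c_{y\sigma}+U\sum_x\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big).\tag{1.1}$$

The hoppings are real, symmetric, translation invariant and of range at most a fixed constant. They vanish unless $\eta_x=-\eta_y$. A pair with $\gamma_{xy}\neq0$ is a *bond*, and **we assume that the bonds connect the lattice**.

Bilayer graphene with the hoppings of [GJ15] is the case $\mathcal A=\{a,\tilde b,\tilde a,b\}$, with $\eta=+1$ on $a,\tilde a$. The hopping $\gamma_0\ne0$ joins $a$ to $b$ and $\tilde a$ to $\tilde b$, $\gamma_1\neq0$ joins $a$ to $\tilde b$, and $\gamma_3$ joins $\tilde a$ to $b$. The honeycomb, square and cubic lattices are other examples.

The Néel operators are

$$N_x^+=\eta_xc^\dagger_{x\uparrow}c_{x\downarrow}=\tfrac12(N_x^1+iN_x^2),\qquad N^-_x=(N_x^+)^\dagger,\qquad N_x^3=\eta_x(n_{x\uparrow}-n_{x\downarrow}).$$

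We write $\bar N^i_\ell$ for the sum of $N_x^i$ over a cube of $\ell^d$ cells, divided by $\ell^d$.

Let $\Lambda$ be a torus with $|\Lambda|$ cells and periodic or antiperiodic boundary conditions. The limit $\Lambda\to\infty$ means that its shortest period diverges. The *finite volume ground state* is the $\beta\to\infty$ limit of the Gibbs state on Fock space. We denote by $e_0$ the limit of the ground state energy per cell, and by $\mathcal K$ the set of translation invariant states of the infinite system with energy $e_0$ per cell. The Néel vector of $\omega\in\mathcal K$ and the *spontaneous Néel magnetization* are

$$\mathbf m(\omega):=\sum_{\alpha\in\mathcal A}\omega(\mathbf N_\alpha),\qquad M:=\max_{\omega\in\mathcal K}|\mathbf m(\omega)|.$$

Equivalently, $M$ is the response to an infinitesimal staggered field, see (2.2).

### 1.2. Main Theorem

**Main Theorem.** *Let $U>0$.*

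*(a) For each unit vector $\mathbf n$ there is exactly one state $\omega_{\mathbf n}\in\mathcal K$ with $\mathbf m(\omega_{\mathbf n})=M\mathbf n$.*

*(b) If $\Lambda_j\to\infty$ and $(\gamma_j,U_j)\to(\gamma,U)$, the corresponding finite volume ground states converge to*

$$\bar\omega:=\int_{S^2}\omega_{\mathbf n}\,\frac{d\mathbf n}{4\pi}.$$

*In particular, $\lim_{\ell\to\infty}\bar\omega\big((\bar N^3_\ell)^2\big)=M^2/3$.*

*(c) The expectation in $\bar\omega$ of every local observable is continuous in $(\gamma,U)$, and $e_0$ is $C^1$ in $(\gamma,U)$. Every periodic ground state, of any period, agrees with $\bar\omega$ on the interaction energy of each site and on $\sum_\sigma(c^\dagger_{x\sigma}c_{y\sigma}+c^\dagger_{y\sigma}c_{x\sigma})$ whenever $\eta_x=-\eta_y$.*

For the monolayer we can also control the order parameter.

**Theorem 1.1.** *For the Hubbard model on the honeycomb lattice with equal nearest neighbor hoppings, $M$ is a continuous function of $U\in[0,\infty)$.*

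**Remarks.**

- By (a), $\bar\omega$ has all the lattice symmetries of $H$. By (c), no periodic ground state of the bilayer has bond energies that break the translations or the $2\pi/3$ rotation. This excludes Kekulé and nematic bond order, also in coexistence with Néel order.
- If $U_c:=\inf\{U:M(U)>0\}$ is finite, Theorem 1.1 gives $M(U)\to0$ as $U\downarrow U_c$. Simulations give $U_c\approx3.8\gamma_0$. We do not prove that $U_c$ is finite.
- The interaction in (1.1) is on-site. The nematic phase of [CTV12] is predicted for interactions of longer range, which we do not treat.

### 1.3. Sketch of the proof

Write $m:=m^3$ and $\omega_+:=\omega_{(0,0,1)}$.

**1 - Analytic directions.** Perturb $H$ by $-s\big(D+h\sum_xN^3_x\big)$ and let $s\to0$. The energy per cell decreases by $s\,\Phi_D(h)+o(s)$, where

$$\Phi_D(h):=\sup_{\omega\in\mathcal K}\big(h\,m(\omega)+D(\omega)\big).\tag{1.2}$$

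If the perturbation preserves the Lee-Yang property, then $\Phi_D$ is analytic for $h>0$. Suppose that $D=-m^2$ could be used. Then $\Phi_D(h)=hM-M^2$ for large $h$, hence for all $h>0$, and no pure phase could have $|m|<M$. This would exclude a first order transition.

**2 - Oscillating perturbations.** The direction $-m^2$ is a long range coupling of the wrong sign, and is not covered by the Lee-Yang theorem. We generate it at second order, from perturbations of size $\sqrt s$ that are covered and that oscillate in imaginary time. They are imaginary longitudinal fields, real transverse fields, and couplings to auxiliary fermions. Through a sum rule, the last of these produce a nearest neighbor exchange of either sign.

**3 - Zero modes.** An oscillating field does not act on excitations of zero energy, so these leave error terms. We control them with Lieb's reflection positivity in spin space.

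### 1.4. Outline

Section 2 collects facts about ground states, and section 3 contains the Lee-Yang theorem. In section 4 we prove (a). Section 5 treats the zero modes and section 6 the analytic directions. We conclude the proof of the Main Theorem in section 7 and prove Theorem 1.1 in section 8. Two computations are deferred to the appendices.

## 2. Ground states

### 2.1. Notation and standard facts

We use the following facts, for which see [BR, Ma96, AM03, NSY18]. Translations are denoted by $\theta_a$, the dynamics by $\alpha_t$, and $\mathcal LA:=[H,A]$. Constants $C$ may change from line to line.

**1 - Locality.** An operator is *almost local* if it is approximated in norm by operators of range $\varrho$, with an error smaller than any power of $1/\varrho$. By the Lieb-Robinson bound, $\int f(t)\alpha_t(A)\,dt$ is almost local if $A$ is and $f$ decays rapidly.

**2 - Spectral measures.** A *ground state* is a state with $\omega(A^\dagger\mathcal LA)\ge0$ for all local $A$. Its GNS representation $(\mathcal H,\Omega)$ carries a Hamiltonian, again denoted by $H$, with $H\geq0$ and $H\Omega=0$. Let $P$ be the projection onto $\ker H$. Each unit vector of $P\mathcal H$ defines a ground state. For local $Y$, let $\mu_Y$ be the spectral measure of $H$ in the vector $Y\Omega$, and set

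$$\check Y:=PYP,\quad R_\delta(Y):=\int\frac{\delta\,d\mu_Y(E)}{E+\delta},\quad R(Y):=\mu_Y(\{0\}),\quad I(Y):=\omega(Y^\dagger Y)-R(Y).\tag{2.1}$$

The last three are affine functions of $\omega$. The function $R_\delta$ is continuous, and decreases to $R$ as $\delta\downarrow0$. Every moment of $\mu_Y$ is bounded uniformly in $\omega$.

Since $e^{-\tau H}$ is a Poisson integral of $e^{itH}$, the correlations $\langle\Omega,A_0e^{-\tau_1H}A_1\cdots e^{-\tau_kH}A_k\Omega\rangle$ are integrals of real time correlations. They therefore converge whenever the states and the dynamics do.

**3 - Invariant states.** $\mathcal K$ is the set of translation invariant ground states. It is compact and convex, its elements are even, and their ergodic components lie in $\mathcal K$. As $\ell\to\infty$, $\omega(\bar N_\ell^i\bar N_\ell^j)$ tends to the mean of $m^im^j$ over these components. For Hermitian, even, almost local $G$, the ground state energy per cell satisfies

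$$e\Big(H-s\sum_a\theta_aG\Big)=e_0-s\max_{\mathcal K}\omega(G)+o(s),\qquad s\downarrow0,\tag{2.2}$$

and limits of the perturbed invariant ground states are maximizers.

### 2.2. Symmetries and matrix representation

Define the pseudospin by $C_x^1+iC_x^2=2c^\dagger_{x\uparrow}c^\dagger_{x\downarrow}$ and $C^3_x=\eta_x(n_{x\uparrow}+n_{x\downarrow}-1)$. Both $\mathbf N$ and $\mathbf C$ transform as vectors under an $SU(2)$ symmetry of $H$. If $\Pi_x$ is the projection onto single occupancy, then

$$(N^i_x)^2=\Pi_x,\qquad(C^i_x)^2=1-\Pi_x,\tag{2.3}$$

and the interaction is $-\frac U2\sum_x\Pi_x$ up to a constant.

Let $\mathcal F$ be the spinless Fock space, with annihilators $c_x$ and parity $\mathcal P$. Following [Li89], we represent $c_{x\uparrow}=\mathcal Pc_x\otimes1$ and $c^\dagger_{x\downarrow}=\eta_x\mathcal P\otimes c_x$ on $\mathcal F\otimes\mathcal F$. With $n^L_x=(c_x^\dagger c_x-\frac12)\otimes1$ and $n^R_x=1\otimes(c_x^\dagger c_x-\frac12)$,

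$$\begin{gathered}H=K\otimes1+1\otimes K-U\sum_xn_x^Ln_x^R,\\ N_x^+=c_x^\dagger\otimes c_x^\dagger,\qquad N_x^3=\eta_x(n^L_x+n^R_x),\qquad C^3_x=\eta_x(n_x^L-n_x^R),\end{gathered}\tag{2.4}$$

where the hopping operator $K$ is real. Vectors are viewed as matrices $\Psi$, so that $A\otimes\bar A$ acts as $\Psi\mapsto A\Psi A^\dagger$. Sums of such maps are called *completely positive* (CP). By Trotter's formula, $e^{-\tau H}$ is CP.

### 2.3. Coupling to auxiliary qubits

The functions $R_\delta$ arise from a Schrieffer-Wolff transformation. Attach finitely many qubits to each cell, with lowering operators $b_k$, and set $\nu_k=b_k^\dagger b_k$ and $\xi_k=b_k+b_k^\dagger$. In the basis where $\xi_k$ is diagonal, $-\nu_k$ generates a Markov process of sign flips.

**Lemma 2.1.** *Let $G,Y_k$ be local, even and Hermitian, let $\delta>0$, and set*

$$H_s=H+\sum_a\theta_a\Big(\sum_k(\delta\nu_k-\sqrt s\,\xi_kY_k)-sG\Big),\qquad f(\omega)=\omega(G)+\frac1\delta\sum_kR_\delta(Y_k).$$

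*Then $e(H_s)=e_0-s\max_{\mathcal K}f+o(s)$. Limits as $s\to0$ of invariant ground states of $H_s$, restricted to the fermions, maximize $f$.*

*Proof.* Fix $\epsilon>0$. For each $Y=Y_k$ there is an even local $A$ such that $B:=Y-\mathcal LA-\delta A$ satisfies $\omega(B^\dagger B)\le\epsilon$ on $\mathcal K$. Indeed, it suffices to truncate $g(\mathcal L)Y$, where $g$ is a smooth, compactly supported cutoff of $1/(E+\delta)$ that agrees with it on a long interval $[0,E_*]$.

Let $S=\sum(Ab^\dagger-A^\dagger b)$, summed over all qubits. Then

$$e^{-\sqrt sS}H_se^{\sqrt sS}=H+\delta\sum\nu-\sqrt s\sum(Bb^\dagger+B^\dagger b)-s\sum_a\theta_aQ+O(s^{3/2}|\Lambda|)$$

with $Q$ local. In the product of $\omega\in\mathcal K$ with the qubit vacuum, the expectation of $Q$ is

$$\omega(G)+\sum_k\big(2\,\mathrm{Re}\langle Y_k\Omega,A_k\Omega\rangle-\langle A_k\Omega,(H+\delta)A_k\Omega\rangle\big)=f(\omega)+O(\epsilon).$$

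These product states give the upper bound on $e(H_s)$.

For the lower bound, use $\sqrt s(Bb^\dagger+B^\dagger b)\le\frac\delta2\nu+\frac{2s}\delta B^\dagger B$. It shows that ground states of $H_s$ converge, along subsequences, to a product of some $\omega\in\mathcal K$ with the vacuum. Along such a subsequence it gives $e(H_s)\ge e_0-s\big(f(\omega)+O(\epsilon)+o(1)\big)$. ∎

**Corollary 2.2.** *$R(C_x^i)=0$ for all $\omega\in\mathcal K$ and $i=1,2,3$. In particular $\omega(C^3_x)=0$.*

*Proof.* This is the Gaussian domination of [KK90]. By (2.4), the interaction is $\frac U2\sum_x(C^3_x)^2$ up to a constant. Replace $C_x^3$ by $C_x^3-f_x(\tau)$, with $f$ real. In the Trotter formula, write each Gaussian factor as a Fourier integral. For $f=0$ the integrand of the partition function has the form $|\mathrm{Tr}A|^2$, and $f$ multiplies it by a phase. So $f$ cannot increase the partition function.

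Take $f_x=\sqrt s\,\xi(\tau)/U$ on the translates of one site, and average over the flip processes. This gives $e(H_s)\geq e_0-s/2U$ for $Y=C_x^3$ and $G=0$. By Lemma 2.1, $R_\delta(C^3_x)\le\delta/2U$. The other components follow by symmetry. ∎

## 3. The Lee-Yang property

### 3.1. Time dependent perturbations

We need the theorem of [RMZT26] for time dependent, non-Hermitian perturbations. We derive this version from the contraction semigroup of Wei [We17] and from Asano contractions [As70].

Set $q_{x\uparrow}=\eta_x(2n_{x\uparrow}-1)$ and $q_{x\downarrow}=-\eta_x(2n_{x\downarrow}-1)$, so that

$$N^3_x=\tfrac12(q_{x\uparrow}+q_{x\downarrow}),\qquad\Pi_x=\tfrac12(1+q_{x\uparrow}q_{x\downarrow}).$$

In terms of Majorana operators, a quadratic operator is $Q=\frac14\sum\psi_i\mathsf A_{ij}\psi_j$, with $\mathsf A$ antisymmetric. The matrix of $\sum q_{x\sigma}$ is $2\mathsf J$, where $\mathsf J$ is a Hermitian involution.

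We call $Q$ *admissible* if $\mathsf J\mathsf A+\mathsf A^\dagger\mathsf J\geq0$, and *neutral* if equality holds. The admissible operators form a convex cone that is closed under adjoints. We use the following examples.

- The operator $zq_{x\sigma}$ is admissible for $\mathrm{Re}\,z\ge0$. If $\mathrm{Re}\,z>0$, then $z\sum_{x\in X}N^3_x$ remains admissible after adding any small quadratic operator supported in $X$.
- A Hermitian quadratic operator that changes $\sum N^3_x$ by $\pm2$ is neutral, since its matrix anticommutes with $\mathsf J$. This covers $N_x^1$, $N^2_x$, and hopping between opposite sublattices.
- If $Q$ is Hermitian, quadratic, and commutes with $\sum N_x^3$, then $iQ$ is neutral. This covers $N_x^3$, $C_x^i$, and hopping within a sublattice.

An *admissible generator* is $Q+\sum_xu_x\Pi_x+\text{const}$, with $Q$ admissible and $u_x\geq0$. An example is $-H$.

**Proposition 3.1.** *Let $\mathcal G_1(\zeta),\dots,\mathcal G_k(\zeta)$ be admissible generators, holomorphic in $\zeta$ on a connected domain. Then $\mathrm{Tr}\prod_ie^{\mathcal G_i(\zeta)}$ either has no zeros or vanishes identically. The same holds for time ordered exponentials.*

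*Proof.* By Hurwitz's theorem we may add $\epsilon\sum q_{x\sigma}$ to the generators and pass to Trotter approximations. It is then enough to prove that the trace is non-zero.

Suppose first that all factors are quadratic. The square of the trace is $\pm\det(1+\mathsf R)$, with $\mathsf R=\prod e^{\mathsf A_i}$ [Kl14]. Admissibility and $\epsilon>0$ give $\mathsf R^\dagger\mathsf J\mathsf R>\mathsf J$. So $\mathsf R$ has no eigenvalue of modulus one, and the trace is non-zero.

Next insert factors $e^{z_jq_j}$ at arbitrary places, with $\mathrm{Re}\,z_j>0$. The trace becomes $F=e^{\sum z_j}p(w)$, where $p$ is affine in each $w_j=e^{-2z_j}$ and has no zeros for $0<|w_j|<1$. Place the $j$-th insertion first, by cyclicity. Then $2\partial_{z_j}\log F$ is the trace of $\mathsf J(\mathsf R-1)(\mathsf R+1)^{-1}$ over the two Majorana indices of $q_j$. The Hermitian part of this matrix is

$$(\mathsf R^\dagger+1)^{-1}(\mathsf R^\dagger\mathsf J\mathsf R-\mathsf J)(\mathsf R+1)^{-1}>0.$$

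Hence $p$ is not divisible by $w_j$. Its zero set is a hypersurface, so $p$ has no zeros in the whole open polydisc.

By Asano's lemma, the multi-affine polynomials without zeros in the open polydisc are closed under coefficientwise products. A factor $e^{Jq_1q_2}$ with $J\geq0$ corresponds to such a product with $1+e^{-2J}(w_1+w_2)+w_1w_2$, which has no zeros there. We insert all the interaction factors in this way, and let $z_j\to0$ by another use of Hurwitz's theorem. ∎

### 3.2. Random perturbations

Averaging does not preserve the absence of zeros. The next lemma gives a substitute.

**Lemma 3.2.** *Let $\mathcal D$ be a disc with real center, let $\Phi$ be continuous on $\mathcal D\cap\mathbb R$, and let $C<\infty$. Suppose that for all real $u_1,\dots,u_k\in\mathcal D$ and $\epsilon>0$ there are arbitrarily large $\mathfrak n$ and random holomorphic functions $Z$ on $\mathcal D$, each realization zero-free or identically zero, such that*

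$$\Big|\mathbb E\prod_iW_i\Big|\ge e^{-\epsilon\mathfrak n},\qquad\mathbb E|W_i|^{2k}\le e^{\epsilon\mathfrak n},\qquad\sup_{\mathcal D}\mathbb E|Z|^2\le e^{C\mathfrak n},$$

*where $W_i=Z(u_i)e^{-\mathfrak n\Phi(u_i)}$. Then $\Phi$ is real analytic.*

*Proof.* By the Hölder and Paley-Zygmund inequalities, $\prod|W_i|\ge\frac12e^{-\epsilon\mathfrak n}$ with probability at least $\frac14e^{-3\epsilon\mathfrak n}$. For small $\epsilon$, the events $|W_i|>e^{3\epsilon\mathfrak n}$ and $\int_{\mathcal D}|Z|^2>e^{(C+1)\mathfrak n}$ have probability $O(e^{-5\epsilon\mathfrak n})$.

So for some realization, $\mathfrak n^{-1}\log|Z|$ is harmonic, is bounded above on compact sets by constants independent of $\epsilon$ and $k$, and is within $O(k\epsilon)$ of $\Phi$ at each $u_i$. Let $\epsilon\to0$, and then let the $u_i$ exhaust a dense set. By Harnack's theorem, a subsequence converges to a harmonic extension of $\Phi$. ∎

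## 4. Uniqueness of the Néel state

We prove (a). Fix any $\omega_+\in\mathcal K$ with $m=M$. A *plus sequence* is a sequence of states $\rho_j$ on cubic tori $\Lambda_j\to\infty$ whose energy and $N^3$-magnetization per cell tend to $e_0$ and $M$. An even local operator $A$ is *null* if $\sum_a|\rho_j(\theta_aA)|=o(|\Lambda_j|)$ for every plus sequence. The null operators form a vector space, closed under adjoints and under complex conjugation in the occupation basis.

**Proposition 4.1.** *$A-\omega_+(A)$ is null for every even local $A$.*

The restrictions to cubes of any $\omega\in\mathcal K$ with $m=M$ form a plus sequence, so the proposition implies (a).

*Proof.* We use induction on the degree $n\geq1$ of $A$ as a polynomial in quadratic operators. By polarization we may take $A=Q^n-\omega_+(Q^n)$, where $Q$ is Hermitian, quadratic, supported in a finite set $X$, and close to $\sum_{x\in X}N^3_x$.

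Suppose that $A$ is not null. Then there are a plus sequence $\rho_j$ and sets $S_j\subset\Lambda_j$ such that $A_j:=\sum_{a\in S_j}\theta_aA$ satisfies $|\rho_j(A_j)|\geq c|\Lambda_j|$, with $c>0$ and with a fixed sign.

**1 - A non-differentiable function.** Let

$$\hat H_j=K_j\Big(h_j^{-1}(H-e_0|\Lambda_j|)+M|\Lambda_j|-\sum_xN_x^3\Big).$$

By (2.2), we can let $h_j\to0$ and $K_j\to\infty$ slowly enough that:

- $\hat H_j\ge-o(|\Lambda_j|)$, also when $h_j$ is replaced by $2h_j$;
- $\hat H_j$ has expectation $o(|\Lambda_j|)$ in $\rho_j$ and in the restriction of $\omega_+$.

Comparing $h_j$ with $2h_j$ shows that any sequence of states with $\langle\hat H_j\rangle=O(|\Lambda_j|)$ is a plus sequence.

Along a subsequence, $|\Lambda_j|^{-1}\max\operatorname{spec}(\lambda A_j-\hat H_j)$ converges to a convex function $\varphi(\lambda)$. The two trial states give $\varphi\ge\varphi(0)=0$, and $\varphi(\lambda)\geq c|\lambda|$ for one sign of $\lambda$. So $\varphi$ is not differentiable at $0$.

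If $n=1$, then $uA_j-\hat H_j$ is an admissible generator for $|u|<1$ and large $j$. Apply Lemma 3.2 to $Z(u)=\mathrm{Tr}\,e^{\beta(uA_j-\hat H_j)}$, with $\mathfrak n=\beta|\Lambda_j|$ and $\beta$ large. It shows that $\varphi$ is analytic, a contradiction.

**2 - Random pulses.** Let $n\ge2$, and let $u$ lie in a small disc around $\pi/2n$. Then $e^{\pm iu}Q$ is admissible. By the induction hypothesis, for small $\epsilon$,

$$O_\pm(u):=\frac{\exp(\epsilon e^{\pm iu}Q)}{\omega_+(\exp(\epsilon e^{\pm iu}Q))}=1+(\text{null})+\frac{\epsilon^n}{n!}e^{\pm inu}A+O(\epsilon^{n+1}).\tag{4.1}$$

For each $a\in S_j$ and each sign, insert $\theta_aO_\pm(u)$ into $\mathrm{Tr}\,e^{-\beta\hat H_j}$ at the times of an independent Poisson process of rate $n!\,\epsilon^{-n}$. Proposition 3.1 applies to the resulting random function $Z(u)$. On the tensor product of $k$ copies of the system,

$$\mathbb E\prod_{i=1}^kZ(u_i)=\mathrm{Tr}\,e^{\beta\mathcal G},\qquad\mathcal G=-\sum_i\hat H_j^{(i)}+\frac{n!}{\epsilon^n}\sum_{a\in S_j,\pm}\Big(\bigotimes_i\theta_aO_\pm(u_i)-1\Big).$$

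For real $u_i$, the operator $\mathcal G$ is Hermitian. By (4.1), it equals $\sum_i\big(2\cos(nu_i)A_j-\hat H_j\big)^{(i)}+O(\epsilon|\Lambda_j|)$, plus terms with a null factor in some copy.

**3 - The terms with a null factor.** In a top eigenvector of $\mathcal G$, each $\hat H_j^{(i)}$ has expectation $O(|\Lambda_j|)$ at fixed $\epsilon$. We claim that in any such state these terms contribute $o(|\Lambda_j|)$.

Write the factor acting on the other copies as a combination of even projections, and split the sum over $a$ into finitely many classes with disjoint supports. Within one class the projections commute, and we condition on their joint values. By Markov's inequality, outside an event of arbitrarily small probability, the conditional state of the remaining copy has $\langle\hat H_j\rangle=O(|\Lambda_j|)$. The claim then follows from the definition of a null operator.

Using product states for the lower bound, we obtain

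$$|\Lambda_j|^{-1}\max\operatorname{spec}\mathcal G=\sum_i\varphi(2\cos nu_i)+O(\epsilon)+o(1).$$

The absolute moments of $Z$ are bounded in the same way, using complex conjugate copies and the Hermitian part of $\mathcal G$. Lemma 3.2 shows that $\varphi(2\cos nu)$ is analytic at $u=\pi/2n$. This is again a contradiction. ∎

If $M=0$, then $\mathcal K$ is a single point and (b) follows. **In sections 5 to 7.1 we assume that $M>0$.** We write $M_x:=\omega_+(N_x^3)$. By uniqueness, $\omega_+$ is ergodic and invariant under spin rotations about the third axis.

## 5. Zero modes

### 5.1. Positive limits

Consider finite volume Hamiltonians $H_j$ obtained from $H$ by a change of $(\gamma,U)$, by real periodic fields coupled to $N^3$, and by a term $-h\sum N^1_x$ with $h\geq0$. We also allow qubits coupled, as in Lemma 2.1, to real affine functions of the $N^3_x$.

A *positive limit* is a limit of the finite volume ground states of such $H_j$, as $\Lambda_j\to\infty$ and all these changes and couplings tend to zero. The positive limits form a closed subset of $\mathcal K$. By (2.2) and (a), they include $\omega_+$ and $\omega_{(1,0,0)}$.

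We subtract from $H_j$ its ground state energy. We regard the values of the $\xi$'s, and the label of a vector in a mixture, as indices of diagonal blocks of the matrix $\Psi$. Then $e^{-\tau H_j}$ is CP.

Let $V_k=(n^L_{x_k}+w_k)(n^R_{x_k}+\bar w_k)$, for finitely many sites $x_k$ and numbers $w_k\in\mathbb C$. A *damped propagator* is

$$\Gamma=\mathbf T\exp\Big(-\int_0^\tau\Big(H_j+\sum_k\epsilon_k(\tau')V_k\Big)d\tau'\Big),$$

with small non-negative step functions $\epsilon_k$. Since $U>0$, the map $\Gamma$ is CP by (2.4). Since the $V_k$ are CP, so is $e^{-\tau H_j}-\Gamma$.

Let $\mathfrak A_0$ be the algebra of local operators that conserve both $\sum n_{x\uparrow}$ and $\sum n_{x\downarrow}$. We will use the following principle twice.

> $(*)$ In the infinite volume limit, a linear identity between ground state expectations that holds for every damped propagator $\Gamma$ also holds with $\Gamma$ replaced by any element of $\mathfrak A_0$.

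To see this, expand in the $\epsilon_k$, and differentiate with respect to the time intervals at $0$. This gives all words in $H$ and the $V_k$. The $V_k$ span $n^L_x$ and $n_x^R$. Double commutators of these with $H$ isolate the hopping of one spin component along one bond. Since the bonds connect the lattice, these operators generate $\mathfrak A_0$.

**Proposition 5.1.** *Let $\omega$ be a positive limit.*

*(i) The operators $\check N^3_x$ commute with one another.*

*(ii) Almost every ergodic component of $\omega$ satisfies $\sum_\alpha R(N_\alpha^\pm)\le\frac12|m^1+im^2|$.*

*Proof.* **1 - Passing to the modulus.** Let $\Psi\in P\mathcal H$ be a unit vector. It is approximated by vectors $e^{-\tau H}A\Omega$, with $A$ local and $\tau$ large. So its state is a limit of finite volume unit vectors $\Psi_j$ with $\langle\Psi_j,H_j\Psi_j\rangle\to0$.

For any CP map $\Gamma$, the polar decomposition and the Schwarz inequality give

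$$|\langle\Psi_j,\Gamma\Psi_j\rangle|\le p_j(\Gamma):=\tfrac12\big\langle|\Psi_j|,\Gamma|\Psi_j|\big\rangle+\tfrac12\big\langle|\Psi_j^\dagger|,\Gamma|\Psi_j^\dagger|\big\rangle.\tag{5.1}$$

Taking $\Gamma=e^{-\tau H_j}$ and differentiating at $\tau=0$ shows that $p_j(H_j)\to0$. A subsequence of $p_j$ therefore converges, with its imaginary time correlations, to a ground state $p$.

Now apply (5.1) to a damped propagator $\Gamma$ and to $e^{-\tau H_j}-\Gamma$. In the limit, $z=\langle\Psi,\Gamma\Psi\rangle$ satisfies

$$|z|\le p(\Gamma),\qquad|1-z|\le1-p(\Gamma).$$

Hence $z=p(\Gamma)$. By $(*)$, the states $\Psi$ and $p$ agree on $\mathfrak A_0$, and thus on its closure.

**2 - Consequences.** This closure contains $N^3_x\alpha_t(N^3_y)$ and $N_x^\pm\alpha_t(N_y^\mp)$. In the state $p$, the expectation of $N_x^3e^{-\tau H}N^3_y$ is real, because this map preserves Hermitian matrices. The expectation of $N_x^\pm e^{-\tau H}N_y^\mp$ is non-negative, because this map is CP. Let $\tau\to\infty$. Since $\Psi$ is arbitrary, $\check N_x^3\check N_y^3$ is Hermitian, which proves (i), and

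$$\check N^+_x\check N^-_y\geq0,\qquad\check N^-_x\check N_y^+\ge0\qquad\text{for all }x,y.$$

Being Hermitian, both products are symmetric under $x\leftrightarrow y$. Hence $X_{xy}:=\check N_x^+\check N_y^-$, which lies between $0$ and $1$, satisfies

$$X_{xy}\ge X_{xy}^2=\check N_x^+(\check N_x^-\check N_y^+)\check N^-_y=X_{xx}X_{yy}.$$

Sum over $x$ and $y$ in a cube. In any translation invariant state given by a vector of $P\mathcal H$, and for every real $\lambda$, we obtain

$$\langle\bar N^+_\ell\bar N^-_\ell\rangle\ge\Big(\sum_\alpha R(N_\alpha^-)\Big)^2\geq2\lambda\sum_\alpha R(N_\alpha^-)-\lambda^2.$$

The average of the ergodic components of $\omega$ over any set of positive measure is such a state. Letting $\ell\to\infty$, the inequality between the outer terms holds for almost every component and all rational $\lambda$. This proves (ii) for $N^-$. The proof for $N^+$ is the same. ∎

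**Lemma 5.2.** *$M_x>0$ for every $x$.*

*Proof.* The state $\omega=\omega_{(1,0,0)}$ is a positive limit. It is non-negative on limits of CP maps, since CP maps have non-negative trace. Hence $M_y=2\omega(N_y^+)\ge0$, and $0\le\omega(\Gamma N_y^+\Gamma')\le M_y/2$ for damped propagators $\Gamma,\Gamma'$.

If $M_y=0$, then $(*)$ gives $\omega(ON_y^+O')=0$ for all $O,O'\in\mathfrak A_0$. Choose $O=O'$ to be the unitary that exchanges the sites $x$ and $y$. This gives $M_x=0$ for all $x$, contrary to $M>0$. ∎

### 5.2. Longitudinal zero modes

The next bound holds in all invariant ground states.

**Proposition 5.3.** *For every $\omega\in\mathcal K$,*

$$\sum_\alpha R(N_\alpha^3-M_\alpha)\le8\,(M-m(\omega)).\tag{5.2}$$

*Proof.* **1 - Reduction to a positive limit.** By Lemma 2.1, the function $\sum_\alpha R_\delta(N^3_\alpha-M_\alpha)+8m$ has a maximizer that is a positive limit. Let $\delta\downarrow0$. Since $R_\delta\downarrow R$, a limit point $\omega$ of these maximizers maximizes $\sum_\alpha R(N_\alpha^3-M_\alpha)+8m$. It suffices to prove (5.2) for this positive limit.

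**2 - Response to a non-uniform field.** Let

$$F(z)=\beta^{-1}\log\mathrm{Tr}\,e^{-\beta(H-\sum z_xN^3_x)},\qquad m_x(z)=\partial_{z_x}F,\qquad\mathrm{Re}\,z_x>0.$$

Proposition 3.1, with one inserted factor $e^{wq}$, gives $\cosh w+\langle q\rangle\sinh w\neq0$ for $\mathrm{Re}\,w>0$. So $\mathrm{Re}\langle q\rangle\ge0$ or $\langle q\rangle=-1$. The second case is excluded by the open mapping theorem, as $|\langle q\rangle|<1$ for real $z$. Thus $\mathrm{Re}\,m_x\ge0$.

For real $z$ we have $m_x\le1$. At real points with all $z_y\geq s/2$, Carathéodory's inequality on complex lines therefore gives $\sum_y|\partial_{z_y}m_x|\le4/s$. So the Hessian of $F$ has norm at most $4/s$. For real $|f_x|\le\frac12$, it follows that

$$F(s(1+f))\le F(s)+s\sum_xf_xm_x(s)+2s\sum_xf_x^2.\tag{5.3}$$

Let $\beta\to\infty$, then $\Lambda\to\infty$, then $s\to0$. By (2.2) and (a), $F(s)/|\Lambda|$ becomes $-e_0+sM+o(s)$, and $m_x(s)\to M_x$.

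The restriction of any ground state to a cube $\Lambda$ has energy at most $e_0|\Lambda|+O(|\partial\Lambda|)$, because no operation inside $\Lambda$ can lower its energy. Use these restrictions as trial states on the left of (5.3). We obtain, as operators on $P\mathcal H$ and uniformly in $f$,

$$\sum_{x\in\Lambda}\big((1+f_x)(\check N^3_x-M_x)-2f_x^2\big)\le o(|\Lambda|).$$

The $\check N_x^3$ commute, by Proposition 5.1. So we may take $f_x=(\check N^3_x-M_x)/4$ on their joint spectrum. The expectation in $\Omega$, divided by $|\Lambda|$, gives (5.2). ∎

## 6. Analytic directions

We say that a function $\Phi$ on $(0,\infty)$ is *of Lee-Yang type* if there is a harmonic function $v$ on $\{\mathrm{Re}\,\zeta>0\}$ with $v(\zeta)\le\Phi(\mathrm{Re}\,\zeta)$, and with equality for real $\zeta$. Such a function is real analytic. By Harnack's theorem, the class is closed under locally uniform limits.

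A bounded function $D$ on $\mathcal K$ is an *analytic direction* if $\Phi_D$, defined in (1.2), is of Lee-Yang type. All the $\Phi_D$ are Lipschitz with constant $M$, so for them pointwise convergence is locally uniform.

### 6.1. Oscillating perturbations

We may add finitely many *dimers* to each cell. A dimer consists of two new sites $u,v$, with $\eta_u=-\eta_v=1$ and Hamiltonian $\delta\sum_\sigma(c^\dagger_{u\sigma}c_{v\sigma}+\text{h.c.})$, $\delta>0$. It has a unique ground state, so $\mathcal K$ is unchanged. The dimers are not counted in $m$.

**Proposition 6.1.** *Let $Y_k$ be finitely many local Hermitian quadratic operators, and let $\kappa_k\in\{1,i\}$ be such that $\kappa_kY_k$ is neutral. For $\lambda_k>0$ and real $g_\alpha$,*

$$D(\omega)=\sum_\alpha g_\alpha\,\omega(\Pi_\alpha)+2\sum_k\kappa_k^2\int\frac{E}{E^2+\lambda_k^2}\,d\mu_{Y_k}(E)\tag{6.1}$$

*is an analytic direction.*

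The integral is the second order effect of the perturbation $2\sqrt s\,\kappa_k\cos(\lambda_k\tau)Y_k$. The proof is in appendix A.

Let $\mathcal C$ be the uniform closure of the functions (6.1) plus constants. It is a convex cone of analytic directions. We call $D$ *two-sided* if both $D$ and $-D$ belong to $\mathcal C$. For example, $\omega(\Pi_x)$ is two-sided.

Integrating (6.1) over $\lambda\in[\delta,\infty)$ shows that, if $\kappa Y$ is neutral,

$$\kappa^2I_\delta(Y)\in\mathcal C,\qquad I_\delta(Y):=\frac2\pi\int\arctan(E/\delta)\,d\mu_Y(E)\ \uparrow\ I(Y)\quad\text{as }\delta\downarrow0.\tag{6.2}$$

### 6.2. The exchange interaction

**Lemma 6.2.** *For every bond $xy$, the function $\omega(\mathbf N_x\cdot\mathbf N_y)$ is two-sided.*

*Proof.* **1 - Pseudospin.** Take $Y=C^i_x\pm C_y^i$ and $\kappa=i$. By Corollary 2.2, $I(Y)=\omega(Y^2)$. This is continuous in $\omega$, so the convergence in (6.2) is uniform by Dini's theorem. Hence $-\omega(Y^2)\in\mathcal C$. By (2.3), $\omega(C_x^iC_y^i)$ is two-sided.

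**2 - The one-particle spectral function.** Let $f$ be real and finitely supported. Let $f_\pm$ be its restrictions to $\{\eta=\pm1\}$, and write $c_\sigma(f)=\sum f_xc_{x\sigma}$. Couple it to a dimer by

$$Y=\sum_\sigma\big(c^\dagger_\sigma(f_+)c_{v\sigma}+c^\dagger_\sigma(f_-)c_{u\sigma}+\text{h.c.}\big),$$

and let $Y'$ be the same operator with $u$ and $v$ exchanged. Then $Y$ and $iY'$ are neutral. Diagonalizing the dimer shows that $\mu_Y$ and $\mu_{Y'}$ are both the translate by $\delta$ of

$$\mu^f:=\frac12\sum_\sigma\big(\mu_{c_\sigma(f)}+\mu_{c^\dagger_\sigma(\eta f)}\big).$$

Letting $\lambda\to0$ in (6.1), we find that $\int(E+\delta)^{-1}d\mu^f$ is two-sided for every $\delta>0$.

The two-sided functions form a closed vector space. Expanding at large $\delta$ therefore shows that all moments of $\mu^f$ are two-sided. So are their polarizations in $f$.

For a bond $xy$, the polarized third moment is proportional to

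$$\sum_\sigma\mathrm{Re}\,\omega\big(\{c^\dagger_{x\sigma},\mathcal L^3c_{y\sigma}\}\big)=\text{const}-\tfrac12U^2\gamma_{xy}\,\omega(\mathbf N_x\cdot\mathbf N_y+\mathbf C_x\cdot\mathbf C_y).\tag{6.3}$$

This identity is verified in appendix B. Together with point 1, it proves the lemma. ∎

### 6.3. Removing the frequency cutoff

Let $\mathcal C'$ be the convex cone of functions

$$D=D_0-\sum_kI(Y_k)+\sum_lI(Y'_l),\qquad D_0\in\mathcal C.$$

Here the $Y_k$ are finite real combinations of the $N_x^3$, and the $Y'_l$ are finite real combinations of the $N^1_x$ and $N_x^2$.

*Every $D\in\mathcal C'$ is an analytic direction.* Indeed, by (6.2), replacing $I$ by $I_\delta$ in the first sum and by $I_{\delta'}$ in the second gives an element of $\mathcal C$. As $\delta\downarrow0$, these continuous functions decrease, so the maxima in (1.2) converge by compactness of $\mathcal K$. As $\delta'\downarrow0$, the resulting functions increase, so the suprema converge again.

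## 7. Proof of the Main Theorem

### 7.1. The thermodynamic limit

Set $\phi_x^i=N^i_x/M_x$, which is allowed by Lemma 5.2. For a bond $b=xy$, let

$$u_b=\phi^3_x-\phi^3_y,\qquad R_b^\perp=R(\phi^1_x+\phi_y^1)+R(\phi_x^2+\phi^2_y).$$

By (2.3), up to multiples of $\omega(\Pi_x)$ and $\omega(\Pi_y)$,

$$\omega(u_b^2)-R_b^\perp=I(\phi_x^1+\phi^1_y)+I(\phi^2_x+\phi_y^2)-2\omega(\boldsymbol\phi_x\cdot\boldsymbol\phi_y).$$

So Lemma 6.2 gives

$$\omega(u_b^2)-R_b^\perp\in\mathcal C'.\tag{7.1}$$

**1 - Comparison of zero modes.** Subtracting $I(u_b)$, we find that $D=R(u_b)-R^\perp_b$ belongs to $\mathcal C'$. The operator $u_b$ is a linear combination of $N_x^3-M_x$ and $N^3_y-M_y$, so (5.2) gives $D\le C(M-m)$. Moreover $D(\omega_+)=0$, by (5.2) and Proposition 5.1(ii).

Hence $\Phi_D(h)=hM$ for $h\geq C$. By analyticity this holds for all $h>0$. Letting $h\to0$,

$$R(u_b)\le R_b^\perp\qquad\text{on }\mathcal K.\tag{7.2}$$

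**2 - A long range coupling of the wrong sign.** Join two sites $x\ne y$ by a path of $n$ bonds $b_i$, and let $u_i=u_{b_i}$. Lagrange's identity reads

$$n\sum_iu_i^2-\sum_{i<j}(u_i-u_j)^2=(\phi^3_x-\phi^3_y)^2.$$

With (7.1), it shows that $\mathcal C'$ contains

$$n\sum_i\big(\omega(u_i^2)-R^\perp_{b_i}\big)-\sum_{i<j}I(u_i-u_j)=\omega\big((\phi^3_x-\phi_y^3)^2\big)-\Delta_{xy},$$

where $\Delta_{xy}=n\sum_iR^\perp_{b_i}-\sum_{i<j}R(u_i-u_j)$. Since $R$ is a non-negative quadratic form, $\sum_{i<j}R(u_i-u_j)\le n\sum_iR(u_i)$. So (7.2) gives $0\le\Delta_{xy}\le n\sum_iR_{b_i}^\perp$.

The squares $(\phi_x^3)^2$ are multiples of $\Pi_x$. Summing over the pairs in a cube, with weights $M_xM_y>0$, we conclude that

$$D_\ell=-\omega\big((\bar N^3_\ell)^2\big)-\Delta_\ell\in\mathcal C'.$$

Here $\Delta_\ell\geq0$, and $\Delta_\ell=0$ in every state such that

$$R(N_\alpha^\pm)=0\qquad\text{for all }\alpha.\tag{7.3}$$

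**3 - The length of the Néel vector.** We have $D_\ell\le-m^2$ on $\mathcal K$, and $D_\ell(\omega_+)\to-M^2$. So $\Phi_{D_\ell}(h)\to hM-M^2$ for $h\ge2M$. Every limit point of $\Phi_{D_\ell}$ is analytic, so this convergence holds for all $h>0$.

Let $\omega\in\mathcal K$ be ergodic and satisfy (7.3). Then $D_\ell(\omega)\to-m(\omega)^2$, and therefore

$$h\,m(\omega)-m(\omega)^2\le hM-M^2\qquad\text{for all }h>0.$$

Letting $h\to0$ gives $|m(\omega)|=M$.

**4 - Proof of (b).** Let $\omega$ be a limit point of the finite volume ground states in (b). It is a positive limit, and it is invariant under spin rotations. So almost every ergodic component satisfies Proposition 5.1(ii) after any rotation in a countable dense set, and by continuity after any rotation at all.

Rotate such a component so that $m^1=m^2=0$ and $m^3\geq0$. It then satisfies (7.3). By point 3 it has $m=M$, and by (a) it equals $\omega_+$. Thus $\omega$ is a mixture of the states $\omega_{\mathbf n}$. Being rotation invariant, it equals $\bar\omega$. ∎

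### 7.2. Dependence on the parameters

We prove (c). Let $(\gamma_j,U_j)\to(\gamma,U)$. By (b), we can choose $\Lambda_j$ so large that the finite volume ground state approximates the state $\bar\omega$ with parameters $(\gamma_j,U_j)$. By (b) again, these finite volume states converge to the state $\bar\omega$ with parameters $(\gamma,U)$. This proves continuity.

The function $e_0$ is concave in $(\gamma,U)$, and the conditions that $U>0$ and that the bonds connect the lattice are open. The bond and interaction energies of any state in $\mathcal K$ form a supergradient of $e_0$. The supergradient given by $\bar\omega$ is continuous. Hence $e_0$ is $C^1$, and all supergradients coincide.

Finally, apply this argument with an enlarged unit cell, which does not change the limit in (b). The preceding proofs are unchanged if $U>0$ is a periodic function of the site. So each bond and each site of the enlarged cell can be varied separately, and the last assertion of (c) follows. ∎

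## 8. Continuity of the transition in the monolayer

We prove Theorem 1.1, with $\gamma_0=1$ and $U$ in a bounded interval. What is needed is an infrared bound. The argument of [DLS78] does not apply directly, because $H$ contains no exchange term. We use the hopping term instead, together with an order parameter that is split in time.

**1 - The order parameter.** For small $|\tau|$, the commutator series for $c^\#(\tau)=e^{\tau H}c^\#e^{-\tau H}$ converges in norm and has exponentially decaying tails, uniformly in $\Lambda$. Identifying $\uparrow,\downarrow$ with $\sigma=\pm1$, set

$$B_x=\frac{\eta_x}{2\epsilon}\sum_\sigma\sigma\int_0^\epsilon\Big(c^\dagger_{x\sigma}(\tfrac\tau2)c_{x\sigma}(-\tfrac\tau2)-c_{x\sigma}(\tfrac\tau2)c^\dagger_{x\sigma}(-\tfrac\tau2)\Big)d\tau.$$

This operator is Hermitian, and $\|B_x-N_x^3\|\le C\epsilon$.

A *mirror* is a line that bisects bonds perpendicularly. Each bond crosses exactly one mirror.

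**Lemma 8.1.** *Let $Y=\sum_bf_b(B_x-B_{x'})$, where $f$ is real and finitely supported on the bonds $b=xx'$ crossing one mirror. Then, in the state $\bar\omega$,*

$$\int\frac{d\mu_Y(E)}E\le\frac C\epsilon\sum_bf_b^2.$$

*Proof.* Since $\bar\omega$ is invariant under $2\pi/3$ rotations, it suffices to treat one direction. Take a rectangular torus, antiperiodic in the direction normal to the mirror. The reflection fixes two lines, which cut the torus into two halves.

As in [Li94, MN96], represent $c_{x\sigma}$ as $\mathcal Pc_{x\sigma}\otimes1$ for $x$ in the left half, and $c^\dagger_{x'\sigma}$ as $\eta_x\mathcal P\otimes c_{x\sigma}$ for its mirror image $x'$. The sign $\eta_x$ is opposite along the two lines, and the boundary condition compensates for this. Thus

$$H=A\otimes1+1\otimes A-\sum_{j\in J}\chi_j\otimes\chi_j,$$

where $A$ is real and the $\chi_j$ are the creation and annihilation operators of the boundary sites.

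Expanding in the last term gives $\mathrm{Tr}\,e^{-\beta H}=\sum_n\|F_n\|_2^2/n!$, where $F_n$ is the real antisymmetric function

$$F_n(\tau_1,j_1;\dots;\tau_n,j_n)=\mathrm{Tr}\big(e^{-\beta A}\,\mathbf T\,\chi_{j_1}(\tau_1)\cdots\chi_{j_n}(\tau_n)\big).$$

Here $\mathbf T$ is fermionic time ordering and the $\chi_j$ evolve with $A$. So the partition function is the squared norm of a vector $F$ in the fermionic Fock space over $L^2([0,\beta]\times J)$.

Insert the time ordered bilinear $\int_0^\beta\sum_bf_bB_x(\tau)\,d\tau$ in this expansion. Its effect is to apply a pair annihilation operator $\mathbf a$ to the left copy of $F$, the factors $\mathcal P$ supplying the permutation signs. The kernel of $\mathbf a$ is real, with squared $L^2$ norm at most $C\beta\|f\|_2^2/\epsilon$. The mirror image of the bilinear applies the same $\mathbf a$ to the right copy. Therefore

$$\Big\langle\mathbf T\Big(\int_0^\beta Y(\tau)\,d\tau\Big)^2\Big\rangle=\frac{2\langle F,\mathbf a^2F\rangle-2\|\mathbf aF\|^2}{\|F\|^2}=\frac{\big\langle F,\big((\mathbf a-\mathbf a^\dagger)^2+[\mathbf a,\mathbf a^\dagger]\big)F\big\rangle}{\|F\|^2}\le\frac{C\beta}\epsilon\|f\|_2^2.$$

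We used that $(\mathbf a-\mathbf a^\dagger)^2\le0$, and that $[\mathbf a,\mathbf a^\dagger]$ is bounded by a constant times the squared norm of the kernel.

The left side differs from $\beta\int_0^\beta\langle Y(\tau)Y\rangle d\tau$ only through times at distance less than $\epsilon$ modulo $\beta$. There, reordering produces anticommutators that decay exponentially in space. They contribute at most $C\beta\|f\|_2^2$. Since $\langle Y(\tau)Y\rangle\geq0$, we can let $\beta\to\infty$ and then $\Lambda\to\infty$, using Fatou's lemma and (b). ∎

**2 - Block averages.** Define $\bar B_\ell$ in the same way as $\bar N^3_\ell$, and let $Y=\bar B_\ell-\bar B_{2\ell}$. Its coefficients are $O(\ell^{-2})$ and sum to zero. So $Y=\sum_bf_b(B_x-B_{x'})$, with $|f_b|\le C/\ell$ and $f$ supported in a region of diameter $C\ell$.

This region meets $O(\ell)$ mirrors, and $\sum f_b^2\le C/\ell$ on each. Lemma 8.1 and the triangle inequality give $\int E^{-1}d\mu_Y\le C\ell/\epsilon$. On the other hand,

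$$\int E\,d\mu_Y=\tfrac12\bar\omega([Y,[H,Y]])\le C\ell^{-2}.$$

By the Schwarz inequality, $\bar\omega(Y^2)\le C(\epsilon\ell)^{-1/2}$. Summing over the scales $\ell,2\ell,4\ell,\dots$ and using (b), we obtain

$$\Big|\,\bar\omega\big((\bar N^3_\ell)^2\big)^{1/2}-\frac M{\sqrt3}\,\Big|\le C\epsilon+C(\epsilon\ell)^{-1/4}.$$

**3 - Proof of Theorem 1.1.** By (c), the first term on the left is continuous in $U>0$. Taking $\epsilon=\ell^{-1/5}$ shows that $M$ is a locally uniform limit of continuous functions on $(0,\infty)$.

It remains to treat $U=0$. By (2.2) and concavity, $M=\inf_{h>0}h^{-1}\big(e_0-e(H-h\sum N^3_x)\big)$, so $M$ is upper semicontinuous. For the free model $M=0$, because the bands vanish on a set of measure zero. Hence $M$ is also continuous at $U=0$. ∎

## 9. Conclusion

For every $U>0$, the ground state of a half-filled bipartite Hubbard model is determined by a single Néel state, possibly of zero magnetization, and it varies continuously with the parameters. In monolayer graphene the magnetization itself is continuous.

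Several questions remain open.

- Continuity of $M$ for the bilayer would follow from an analogue of Lemma 8.1, but our proof of that lemma uses a spatial reflection positivity that we do not have for Bernal stacking.
- We have identified the limits of finite volume ground states, and the bond and interaction energies of all periodic ones. To show that every state of $\mathcal K$ is a mixture of the $\omega_{\mathbf n}$, it would suffice to extend Proposition 5.1(ii) to all of $\mathcal K$.
- The method does not locate the set where $M>0$, and gives no critical exponents.

## Appendix A. Proof of Proposition 6.1

We use an imaginary time version of the normal form for driven systems, see e.g. [ADHH17].

**1 - The drive.** Fix an integer $p$. For each $k$ and each class $r\in\mathbb Z^d/p\mathbb Z^d$, choose a frequency $\lambda_{kr}>0$ within $1/p$ of $\lambda_k$, so that all of them are rationally independent. Set

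$$Y_{kr}=\sum_{a\in r}\theta_aY_k,\qquad V(\tau)=\sum_{k,r}2\kappa_k\cos(\lambda_{kr}\tau)Y_{kr},\qquad G_\zeta=\sum_x\big(g_x\Pi_x+\zeta N_x^3\big),$$

where $g_x$ is the periodic extension of $g_\alpha$. Let $\mathcal G(\tau)=H-\sqrt sV(\tau)-sG_\zeta$. Since $U>0$, the generator $-\mathcal G(\tau)$ is admissible for small $s$ and $\mathrm{Re}\,\zeta>0$. Let $W(\zeta)$ be the propagator of $\dot\psi=-\mathcal G\psi$ over the time $T=s^{-3/4}$.

**2 - Normal form.** Substitute $\psi=e^{S}\tilde\psi$, with $S=\sum_{n=1}^3s^{n/2}S_n(\tau)$. The new generator is $\tilde{\mathcal G}=e^{-S}\mathcal Ge^S+e^{-S}\partial_\tau e^S$. Its coefficient of order $s^{n/2}$ is $\mathcal LS_n+\dot S_n+F_n$, where $F_n$ is a trigonometric polynomial in $\tau$, built from $V$, $G_\zeta$ and the earlier $S$'s.

A component $e^{i\lambda\tau}F$ of $F_n$ with $\lambda\neq0$ is cancelled by a term $-e^{i\lambda\tau}(\mathcal L+i\lambda)^{-1}F$ in $S_n$. The resolvent is an integral of $\alpha_t$ against a decaying exponential. So all these operators are periodic sums of almost local terms.

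The frequencies of $F_1$ and $F_3$ are sums of an odd number of $\pm\lambda_{kr}$, and none is zero. We have $F_1=-V$ and $F_2=-\frac12[V,S_1]-G_\zeta$. The constant component of $F_2$ is $-Q-G_\zeta$, where

$$Q=\sum_{k,r}\kappa_k^2\Big[Y_{kr},\frac{\mathcal L}{\mathcal L^2+\lambda_{kr}^2}Y_{kr}\Big]$$

is Hermitian.

Truncate all local terms at range $\varrho=s^{-c}$, and work on a torus much larger than $\varrho$, with side divisible by $p$. The truncation errors are smaller than any power of $s$. An $n$-fold commutator of $S$ with a local term is bounded by $n!\,(C\sqrt s\varrho^d)^n$, so the commutator series converge. For $c$ small enough,

$$\tilde{\mathcal G}(\tau)=H_{\rm eff}+\mathcal E(\tau),\qquad H_{\rm eff}=H-s(Q+G_\zeta),\qquad|||\mathcal E|||+|||\dot{\mathcal E}|||\le Cs^{15/8}.\tag{A.1}$$

Here $|||\sum_X\mathcal E_X|||=\sup_x\sum_{X\ni x}|X|\,\|\mathcal E_X\|$. The constant depends on $p$, and is uniform in $\tau$, in $\Lambda$, and in $\zeta$ on compact sets.

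**3 - Growth of the propagator.** We claim that

$$\log\|W(\zeta)\|\le-T\min\operatorname{spec}(\mathrm{Re}\,H_{\rm eff})+o(sT|\Lambda|),\quad\text{with equality for real }\zeta.\tag{A.2}$$

The factors $e^{\pm S}$ at the two ends contribute $O(\sqrt s|\Lambda|)=o(sT|\Lambda|)$, so it suffices to consider $\tilde\psi$. Write $\tilde{\mathcal G}=A+iB$ with $A,B$ Hermitian, and let $\langle\cdot\rangle$ be the normalized expectation in $\tilde\psi(\tau)$. Then $\frac d{d\tau}\log\|\tilde\psi\|=-\langle A\rangle$, which gives the upper bound.

For real $\zeta$, both $B$ and $\dot A$ come from $\mathcal E$. Hence

$$\frac d{d\tau}\langle A\rangle=-2\big(\langle A^2\rangle-\langle A\rangle^2\big)+\langle\dot A\rangle+i\langle[B,A]\rangle\le Cs^{15/8}|\Lambda|.$$

Start from a ground state of $H_{\rm eff}$. Up to time $T$, the expectation $\langle A\rangle$ exceeds $\min\operatorname{spec}H_{\rm eff}$ by at most $Cs^{9/8}|\Lambda|=o(s|\Lambda|)$. This gives the lower bound.

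**4 - Conclusion of the proof.** The terms of $Q$ that involve two different translates of $Y_k$ involve translates at distance at least $p$. Their norm per cell tends to zero as $p\to\infty$. The remaining terms converge, in norm per cell, to the translates of $\sum_k\kappa_k^2[Y_k,\mathcal L(\mathcal L^2+\lambda_k^2)^{-1}Y_k]$. The ground state expectation of this operator is the second sum in (6.1). By (2.2),

$$|\Lambda|^{-1}\min\operatorname{spec}(\mathrm{Re}\,H_{\rm eff})=e_0-s\big(\Phi_D(\mathrm{Re}\,\zeta)+o(1)\big),$$

as $\Lambda\to\infty$, $s\to0$ and $p\to\infty$, in this order.

The function $Z(\zeta)=\mathrm{Tr}\big(W(\bar\zeta)^\dagger W(\zeta)\big)^n$ is holomorphic, and positive for real $\zeta$. By Proposition 3.1 it has no zeros for $\mathrm{Re}\,\zeta>0$. Take $n$ so large that $nsT\to\infty$, which makes the dimension of the Fock space negligible. By (A.2), along a diagonal sequence, the harmonic functions

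$$\frac{\log|Z(\zeta)|}{2nsT|\Lambda|}+\frac{e_0}s$$

are at most $\Phi_D(\mathrm{Re}\,\zeta)+o(1)$, and converge to $\Phi_D$ on the real axis. By Harnack's theorem, a subsequence converges to the required function $v$. ∎

## Appendix B. The third moment sum rule

We verify (6.3). Sum rules of this type go back to [HL67].

By time invariance of $\omega$, the derivation $\mathcal L$ is symmetric for the form $(A,B)=\omega(\{A^\dagger,B\})$. Let $\tilde c_{x\sigma}=c_{x\sigma}(2n_{x,-\sigma}-1)$. Suppressing $\sigma$,

$$\mathcal Lc_x=\sum_z\gamma_{xz}c_z-\frac U2\tilde c_x,\qquad(c_x,c_z)=(\tilde c_x,\tilde c_z)=\delta_{xz},\qquad\sum_\sigma(c_x,\tilde c_z)=2\eta_x\delta_{xz}\,\omega(C_x^3)=0.$$

The last equality is Corollary 2.2. Expanding $(c_x,\mathcal L^3c_y)=(\mathcal Lc_x,\mathcal L\mathcal Lc_y)$ therefore gives

$$\sum_\sigma(c_x,\mathcal L^3c_y)=\text{const}+\frac{U^2}4\sum_\sigma(\tilde c_x,\mathcal L\tilde c_y),$$

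with a constant independent of $\omega$.

Only the hopping along $xy$ contributes to the last anticommutator. Its contribution to $\mathcal L\tilde c_{y\uparrow}$ is

$$\gamma_{xy}\Big(c_{x\uparrow}(2n_{y\downarrow}-1)-2c_{y\uparrow}\big(c^\dagger_{x\downarrow}c_{y\downarrow}-c^\dagger_{y\downarrow}c_{x\downarrow}\big)\Big).$$

Hence

$$\{\tilde c^\dagger_{x\uparrow},\mathcal L\tilde c_{y\uparrow}\}=\gamma_{xy}\Big((2n_{x\downarrow}-1)(2n_{y\downarrow}-1)+4c^\dagger_{x\uparrow}c_{x\downarrow}c^\dagger_{y\downarrow}c_{y\uparrow}-4c^\dagger_{x\uparrow}c^\dagger_{x\downarrow}c_{y\downarrow}c_{y\uparrow}\Big).$$

Add the same expression with the spins exchanged, take the Hermitian part, and use $\eta_x\eta_y=-1$. The result is $-2\gamma_{xy}(\mathbf N_x\cdot\mathbf N_y+\mathbf C_x\cdot\mathbf C_y)$, which gives (6.3). ∎
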